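# Bubble trees in all dimensions: energy identity and no necks for maps with $L^2$ tension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Naber and Valtorta proved the energy identity for stationary harmonic maps. We prove it, in every dimension and for every closed target, assuming only that the tension fields are bounded in $L^2$. The exponent 2 is sharp. We also prove that the bubbles are connected to each other and to the weak limit. The results cover Ginzburg–Landau approximations, and so give energy quantization for the harmonic map flow into arbitrary targets. For stationary harmonic maps the same method bounds $\int|\nabla^l u|^{2/l}$ for every $l$. The case $l=2$ is the recently proved $W^{2,1}$ conjecture.

## 1. Results

Let $(M,g)$ be a smooth Riemannian manifold of dimension $m\ge3$, and put $k=m-2$. Let $N\subset\mathbb R^Q$ be a smooth closed submanifold with second fundamental form $A$. Write $E(\omega)=\int_{S^2}|\nabla\omega|^2$.

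### Previous results

- For stationary harmonic maps, Lin [L] proved that the defect measure is $k$-rectifiable. The *energy identity* says that its density is a sum of energies of harmonic spheres. It was proved by Lin–Rivière [LR] for round sphere targets and by Naber–Valtorta [NV] for all targets. X. Li [Li1] proved it for critical points of the Ginzburg–Landau approximation.
- Dai–Wang–Wang [DWW] and X. Li [Li2] proved the stronger bound $\int|\nabla^2u|\le C$ for stationary harmonic maps on Euclidean domains.
- For surfaces, the energy identity and the no-neck property hold with $L^2$ tension (Ding–Tian [DT], Qing–Tian [QT]; Parker [P] for harmonic maps). Moser [M] studied energy concentration with $L^2$ tension for $m=3,4$.
- For the flow, Lin–Wang [LW] proved rectifiability of the defect measure, and quantization for round sphere targets.

### Admissible maps

Fix $d_0>0$ such that the nearest point projection onto $N$ is smooth within distance $3d_0$. As in Chen–Struwe [CS], let $F$ be a smooth nondecreasing function of $\operatorname{dist}(\cdot,N)^2$ that equals it within distance $d_0$ and is constant beyond distance $2d_0$. Fix $R_0$ with $N\subset B_{R_0}$.

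A map $u$ is *admissible with tension* $\tau\in L^2$ if it is of one of two types.

**(H)** Here $u\in W^{1,2}(M,N)$, $e=|\nabla u|^2$, and $\Delta u-A(\nabla u,\nabla u)=\tau$ weakly. Moreover, for all compactly supported smooth vector fields $\xi$,
$$\int T:\nabla\xi=2\int\tau\cdot\nabla_\xi u,\qquad T=e\,g-2\,du\otimes du. \tag{1.1}$$

**(GL)** Here $u\in C^\infty(M,\mathbb R^Q)$ with $|u|\le R_0$, and for some $\varepsilon>0$,
$$e=|\nabla u|^2+\varepsilon^{-2}F(u),\qquad \tau=\Delta u-\tfrac12\varepsilon^{-2}\nabla F(u).$$
Identity (1.1) is then automatic.

Type (H) includes all stationary harmonic maps and all smooth maps with finite energy and $L^2$ tension. For type (H) we set $\varepsilon=0$ and read $\varepsilon^{-2}F(u)$ as $0$.

**Theorem A.** *Let $u_j$ be admissible, with $\varepsilon_j\to0$ and $\sup_j\int(e_j+|\tau_j|^2)<\infty$. Suppose that $u_j\rightharpoonup u$ in $W^{1,2}_{loc}$ and $e_j\,dv\rightharpoonup|\nabla u|^2dv+\nu$. Then $\nu=\Theta\,\mathcal H^k\llcorner\Sigma$, with $\Sigma$ rectifiable and $\Theta\ge\eta_0>0$.*

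*Moreover, $\mathcal H^k$-a.e. $x_0\in\Sigma$ is a Lebesgue point of $u$, and there are nonconstant harmonic maps $\omega_1,\dots,\omega_J:S^2=\mathbb R^2\cup\{\infty\}\to N$, with $J\le\Theta(x_0)/\eta_0$, such that:*

1. *(Energy identity.) $\Theta(x_0)=\sum_aE(\omega_a)$.*
2. *(No necks.) $\bigcup_a\omega_a(S^2)$ is connected and contains $u(x_0)$.*
3. *(Convergence.) Take normal coordinates $(x,y)\in\mathbb R^2\times\mathbb R^k$ at $x_0$ with $T_{x_0}\Sigma=\{x=0\}$. Along a subsequence there are $\rho_j\to0$, $y_j\to0$, and centres and scales $x_j^a,r_j^a=o(\rho_j)$ such that $u_j(x^a_j+r^a_jx,\,y_j+r^a_jy)\rightharpoonup\omega_a(x)$ in $W^{1,2}_{loc}(\mathbb R^m)$ and*
$$\sup_{|x|\le\rho_j}\Big|u_j(x,y_j)-u(x_0)-\sum_a\Big[\omega_a\Big(\frac{x-x_j^a}{r_j^a}\Big)-\omega_a(\infty)\Big]\Big|\to0 .$$
*For $a\ne b$ we have $r^a_j/r^b_j+r^b_j/r^a_j+|x^a_j-x^b_j|/r^a_j\to\infty$. Every point of these discs is a Lebesgue point of $u_j$.*

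The main theorem of [NV] is statement 1 for type (H) with $\tau_j=0$.

**Corollary B.** *Let $M$ be closed. Let $u_j$ be smooth solutions on $M\times(0,t_0)$ of $\partial_tu_j=\tau_j$ with uniformly bounded energies, either of type (H) or of type (GL) with $\varepsilon_j\to0$. Along a subsequence, $e_j(t)\,dv\rightharpoonup|\nabla u(t)|^2dv+\nu_t$ for every $t$. For a.e. $t$, all conclusions of Theorem A hold for $\nu_t$.*

**Theorem C.** *Let $u:M\to N$ be stationary harmonic with energy at most $\Lambda$. For every compact $M'\subset M$ and every integer $l\ge2$,*
$$\int_{M'\cap\operatorname{Reg}u}|\nabla^lu|^{2/l}\le C(l,M',M,N,\Lambda).$$

**Proposition D.** *Suppose that $N$ admits a nonconstant harmonic sphere. Then the exponent $2/l$ in Theorem C cannot be increased, and Theorem A fails if the tension is bounded only in $L^q$ with $q<2$.*

To my knowledge, the following are new:

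- the energy identity with $L^2$ tension for general targets and $m\ge3$;
- the no-neck statement, including attachment to $u(x_0)$;
- Corollary B for general targets;
- Theorem C for $l\ge3$.

For stationary harmonic maps on Euclidean domains, the annular estimate [Li2, Theorem 3.2] also controls oscillation across necks, so it is close to part of statement 2 in that case. Our constants come from compactness arguments and are not effective.

### Method and tools

The main estimate, Theorem 10, says that *every positive power* of the Jones $\beta$-numbers of the energy measure is summable over the scales at which energy concentrates. The reason is that the transverse second moment of the energy is subharmonic in the linearized limit.

The proof uses Allard's tilt estimate and harmonic blow-up [A], cone splitting [CN], $\beta$-numbers as in [NV2], and Lin's choice of slices [L]. Section 3 adapts the regularity argument of [B, RS], using Schoen's device of maximizing a weighted quantity. Second moments, and the pairing of normal with tangential variations, also appear in [Li2] and [DWW]. No result of [NV], [Li2] or [DWW] is used.

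Besides textbook analysis, we use the following results. On the unit ball $B\subset\mathbb R^m$ put $\|f\|_{\mathcal M}^2=\sup_{x,s}s^{-k}\int_{B\cap B_s(x)}|f|^2$.

- **(T1)** [RS, Lemma 3.1] Let $\Omega$ be an $\mathfrak{so}(Q)$-valued vector field on $B$ with $\|\Omega\|_{\mathcal M}$ small. There is $P\in W^{1,2}(B,SO(Q))$ such that $\Xi=P^{-1}\nabla P+P^{-1}\Omega P$ is divergence free and $\|\nabla P\|_{\mathcal M}+\|\Xi\|_{\mathcal M}\le C\|\Omega\|_{\mathcal M}$.
- **(T2)** [St, Ch. IV, §2] For $J$ in the Hardy space and $w$ bounded, $|\int Jw|\le C\int J^*w^\#$. Here $w^\#$ is the sharp maximal function, and $J^*(x)$ is the supremum of $|\int J\phi|$ over $s>0$ and $\phi\in C_c^\infty(B_s(x))$ with $|\nabla\phi|\le s^{-m-1}$.
- **(T3)** [CF] For $1\le t<2$, the maximal operator $M_tf=(M|f|^t)^{1/t}$ is bounded for $\|\cdot\|_{\mathcal M}$.
- **(T4)** [Pr] A Radon measure whose $k$-density exists and is positive and finite a.e. is $k$-rectifiable. This applies on $M$ by isometric embedding.
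- **(T5)** [H, SU] A finite-energy weakly harmonic map $\mathbb R^2\to N$ extends to a smooth harmonic sphere. The energies of nonconstant harmonic spheres have a positive lower bound.
- **(T6)** [B] If $u$ is stationary harmonic and $r^{-k}\int_{B_r}|\nabla u|^2\le\eta_B$, then $u$ is smooth on $B_{r/2}$, with scale-invariant bounds on all derivatives. This is used only for Theorem C.

## 2. Preliminaries

All statements are local. After multiplying $g$ by a large constant, we work in a ball $B_{10}(o)$. We may assume that normal coordinates about each of its points satisfy $|g_{ab}-\delta_{ab}|\le K|X|^2$ and $|\partial g_{ab}|\le K|X|$ for $|X|\le20$, with $K$ small. On bounded sets, two such coordinate systems differ from a rigid motion by $O(K)$.

Balls are open, $u_B$ denotes a mean value, and $\alpha_k$ is the volume of the unit $k$-ball. Constants may depend on $m,N,F,R_0$.

Define the following, with the measures extended by zero outside the ball under consideration:
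$$\mu=e\,dv,\qquad \sigma=(|\tau|^2+Ke)\,dv,$$
$$\theta(z,r)=r^{-k}\mu(B_r(z)),\qquad h(z,r)=\big(r^{2-k}\sigma(B_r(z))\big)^{1/2}.$$
Rescaling $B_r(z)$ to unit size replaces $\mu,\sigma,K,\varepsilon$ by $r^{-k}\mu,\ r^{2-k}\sigma,\ r^2K,\ \varepsilon/r$.

In normal coordinates, with $T$ computed in the Euclidean metric, (1.1) gives, for $\xi$ supported in $B_R$,
$$\Big|\int T:\nabla\xi\,dX\Big|\le C\int|\tau||\nabla u||\xi|+C_R\|\xi\|_{C^1}K\mu(B_R). \tag{2.1}$$
Radial fields in (1.1) give the monotonicity formula: for a.e. $s$,
$$\partial_s\theta(z,s)=2s^{-k}\!\int_{\partial B_s(z)}\!|\partial_su|^2+2s^{-k-1}\!\int_{B_s(z)}\!\varepsilon^{-2}F(u)+O\big(h\,\theta^{1/2}/s\big). \tag{2.2}$$
Hence
$$\theta(z,r)^{1/2}\le\theta(z,R)^{1/2}+C\int_r^Rh(z,s)\,\frac{ds}s\qquad(r<R). \tag{2.3}$$

We use three maximal functions of $\sigma$, where $r=0$ is allowed:
$$S(z,r)=\sup_{s\ge r}\frac{h(z,s)}s,\qquad S^R(z)=\sup_{s\le R}\frac{h(z,s)}s,$$
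$$V(z,r)=\sup_{r\le s\le1}s^{(1-k)/2}\big\|(2-d(z,\cdot)/s)_+\big\|_{L^2(\sigma)}.$$
Note that $V\le CS$, and that $h(z,s)\le s^{1/2}V(z,r)$ for $r\le s\le1$. So (2.3) gives
$$\theta(z,s)^{1/2}\le\theta(z,1)^{1/2}+CV(z,r)\qquad(r\le s\le1). \tag{2.4}$$

**Lemma 1.**

(a) *If $d(z,z')\le\rho$ and $r\le\rho\le1$, then $V(z',r')\le V(z,r)+C\rho^{1/2}S(z',r')$ for all $r'\le1$.*

(b) *If a measure $\gamma$ satisfies $\gamma(B_s(x))\le s^k$ for all $x$ and all $s\ge r$, then $\int_{B_R(z)}S(\cdot,r)\,d\gamma\le CR^kS(z,R)$ for $R\ge r$.*

(c) *$\mu\big(B_R(z)\cap\{S^R>t\}\big)\le C\big(t^{-2}\theta(z,6R)+R^2\big)\,\sigma(B_{2R}(z))$.*

*Proof.* (a) Radii $s\le\rho$ contribute at most $C\rho^{1/2}S(z',r')$. For $s\ge\rho$ use
$$(2-d(z',\cdot)/s)_+\le(2-d(z,\cdot)/s)_++(\rho/s)1_{B_{2s}(z')}.$$

(b) Radii $s\ge R$ contribute at most $CS(z,R)$ pointwise. For the supremum over $r\le s\le R$, Vitali's lemma bounds the $\gamma$-measure of the level set $\{>t\}$ by $\min\{R^k,Ct^{-2}\sigma(B_{2R}(z))\}$. Integrate in $t$.

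(c) For $x$ in the set, choose $s_x\le R$ with $h(x,s_x)>ts_x$ and larger than half the supremum of such radii. Then
$$\theta(x,5s_x)\le C(\theta(z,6R)+R^2t^2).$$
This follows from inclusion if $5s_x\ge R$, and from (2.3) otherwise. Since $s_x^k<t^{-2}\sigma(B_{s_x}(x))$, Vitali's lemma finishes the proof. ∎

In normal coordinates at $z$, define
$$\beta(z,r)^2=\min_L\ r^{-m}\int_{B_r(z)}\operatorname{dist}(X,L)^2\,d\mu,$$
where $L$ ranges over affine $k$-planes. Given $L$, we use Euclidean coordinates $X=(x,y)\in\mathbb R^2\times\mathbb R^k$ with $L=\{x=0\}$, and put
$$e^\parallel=|\nabla_yu|^2+\varepsilon^{-2}F(u).$$

**Lemma 2.**

(a) *For every $w\in W^{1,2}$ and every $L$, $\ \int_{B_r}|w-w_{B_r}|^2\le C\int_{B_{8r}}|x|^2|\nabla w|^2$.*

(b) *If $u$ is admissible and $L$ meets $B_1$, then $\int_{B_1}e^\parallel\le C\int_{B_2}|x|^2d\mu+C\sigma(B_2)$.*

*Proof.* (a) Take $r=1$. If $L$ misses $B_2$, this is Poincaré's inequality. Otherwise $B_1\subset Z=\{|x|<3,\ |y|<1\}\subset B_8$. Apply the planar Hardy inequality $\int|f|^2\le\int|x|^2|\nabla_xf|^2$ to $f=\chi(x)(w-c)$, where $\chi$ is a cutoff equal to $1$ on $\{|x|\le1\}$. Bound the remaining terms by Poincaré's inequality on the connected set $Z\cap\{|x|>1\}$.

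(b) Take a cutoff $\chi$ between $B_1$ and $B_2$ that is independent of $x$ near $L$, so that $|\nabla_x\chi|\le C|x|$. For $\xi=\chi^2\,(x,0)$,
$$T:\nabla\xi\ge2\chi^2e^\parallel-C|x|^2e-C\chi|x||\nabla u||\nabla_yu|.$$
Apply (2.1) and Young's inequality. ∎

## 3. Small energy

For $m\ge5$, an $L^2$ bound on the tension is supercritical, and small energy does not imply continuity. We show that the exceptional set carries negligible energy.

**Lemma 3.** *Let $u_j$ be admissible on unit balls $B_1$, in normal coordinates, with $K_j\to0$ and $\varepsilon_j\to\varepsilon\in[0,\infty]$. Suppose that $b_j\to0$, $\mu_j(B_1)\le b_j^2$ and $\sigma_j(B_1)=o(b_j^2)$. Suppose also that*
$$\int_{B_R}|u_j-(u_j)_{B_1}|\,d\mu_j=o(b_j^2)\quad\text{for every }R<1. \tag{3.1}$$
*Then, along a subsequence, $b_j^{-2}\mu_j\rightharpoonup e_\infty dX$ with $e_\infty$ smooth and subharmonic. If $\varepsilon=0$, then $b_j^{-1}\nabla u_j\to\nabla v$ in $L^2_{loc}$, where $v$ is harmonic and $e_\infty=|\nabla v|^2$.*

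*Proof.* Suppose first that $\varepsilon<\infty$. Let $p_j\in N$ be nearest to $(u_j)_{B_1}$. Since $\operatorname{dist}(u_j,N)^2\le CF(u_j)$, the maps $v_j=(u_j-p_j)/b_j$ are bounded in $W^{1,2}$. Let $v$ be a weak limit.

*Case $\varepsilon=0$.* Let $\Pi:\mathbb R^Q\to\mathbb R^Q$ be smooth and equal to the nearest point projection within distance $2d_0$ of $N$. Then $D\Pi\,\nabla F=0$. So for both types,
$$|\Delta\Pi(u_j)|\le C(e_j+|\tau_j|),\qquad|\Pi(u_j)-u_j|^2\le CF(u_j).$$
Hence $v$ is harmonic.

Put $\Phi_j(w)=|\Pi(w)-p_j|^2+F(w)$. Then $\nabla\Phi_j(p_j)=0$ and $\nabla^2\Phi_j(p_j)=2I$. Also $\nabla\Phi_j\cdot\nabla F=|\nabla F|^2$, which equals $4F$ near $N$. Therefore
$$|\Delta\Phi_j(u_j)-2e_j|\le C|u_j-p_j|\,(e_j+|\tau_j|).$$
For type (H) this follows directly by testing the equation with cutoffs of $u_j-p_j$.

By (3.1), the right side is $o(b_j^2)$ in $L^1_{loc}$. Also $b_j^{-2}\Phi_j(u_j)\to|v|^2$ in $L^1$. Thus $b_j^{-2}e_j\rightharpoonup\frac12\Delta|v|^2=|\nabla v|^2$, which gives strong convergence.

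*Case $0<\varepsilon<\infty$.* Now $\Delta v_j$ is bounded in $L^2$, so convergence is locally strong. The limit solves $\Delta v=\varepsilon^{-2}v^\perp$, where $\perp$ denotes the component normal to $N$ at $\lim p_j$. So $e_\infty=|\nabla v|^2+\varepsilon^{-2}|v^\perp|^2$ is subharmonic.

*Case $\varepsilon=\infty$.* Put $v_j=(u_j-(u_j)_{B_1})/b_j$. Since $|\nabla F|^2\le CF$, we have $\Delta v_j\to0$ in $L^2$. The functions $\sqrt{F(u_j)}/(\varepsilon_jb_j)$ are bounded in $L^2$, and their gradients tend to $0$ in $L^2$. So $e_\infty=|\nabla v|^2+\text{const}$, with $v$ harmonic. ∎

**Lemma 4.** *There are $\eta_1,C>0$ with the following property. If $u$ is admissible on $B_r(z_0)$ and $t:=\theta(z_0,r)^{1/2}+rS^r(z_0)\le\eta_1$, then $z_0$ is a Lebesgue point of $u$ and*
$$|u(z_0)-u_{B_r(z_0)}|\le Ct^{1/2}.$$

*Proof.* **Step 1: reduction.** Rescale the ball to $B_4(z_0)$ and restrict $\sigma$ to it. Fix $1<q<m/(m-1)$. Define
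$$\Gamma(z,s)=\min\Big\{1,\Big(s^{q-m}\int_{B_s(z)}|\nabla u|^q\Big)^{1/q}\Big\}\ \text{ for (H)},\qquad\Gamma(z,s)=\min\{1,\theta(z,s)^{1/2}\}\ \text{ for (GL)}.$$
The mean oscillation of $u$ on $B_s(z)$ is at most $C\Gamma(z,s)$, and $\Gamma\le C\theta^{1/2}$. Put
$$D(z,s)=\eta\,(1-d(z,z_0))-V(z,s),\qquad W(z,s)=s^{1/2}(1+S(z,s)).$$

We claim that, for a suitable small $\eta$,
$$\mu(B_4(z_0))\le\eta^2\quad\Longrightarrow\quad\Gamma D\le CW\ \text{ on }B_1(z_0)\times(0,1]. \tag{3.2}$$
Given (3.2), take $\eta_1\ll\eta$. Then $D(z_0,s)\ge\eta/2$, so (3.2) and (2.3) give $\Gamma(z_0,s)\le C\min\{s^{1/2},t\}$. Summing over dyadic $s$ proves the lemma.

**Step 2: an almost extremal ball.** Let $\mathcal K=\sup\Gamma D/(W+\delta)$. For (H), take any $\delta>0$. For (GL), take $\delta=0$; the supremum is then finite because $u$ is smooth. We must bound $\mathcal K$ independently of $u$ and $\delta$, so we may assume it is large.

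Choose $(z,r)$ at which the quotient is at least $\mathcal K/2$. Let $\Gamma_0,D_0,W_0$ be the values there, and put $\lambda=W_0/D_0$. Then
$$r^{1/2}\le W_0\le\lambda\le2\Gamma_0/\mathcal K. \tag{3.3}$$
Let $R=r/\kappa$, where $\kappa\le1/8$ is fixed below. We may assume $6R\le1$. By (2.4) and the choice of $(z,r)$, for $r\le s\le6R$,
$$\theta(z,s)\le C\eta^2,\qquad\Gamma(z,s)\le2(s/r)^{1/2}\Gamma_0,\qquad h(z,s)\le C_\kappa\lambda. \tag{3.4}$$

For $x\in B_R(z)$ put
$$H(x)=1+\frac{1+S(x,0)}{1+S(z,r)}.$$
Lemma 1(a) gives $D(x,s)\ge D_0(1-C_\kappa\lambda H(x))$ for all $s\le1$. With this constant $C_\kappa$, let $G=\{x\in B_R(z):C_\kappa\lambda H(x)\le\frac12\}$. For $x\in G$ and $s\le1$, (2.4) and the definition of $\mathcal K$ give
$$\theta(x,s)\le C\eta^2,\qquad\Gamma(x,s)\le4\Gamma_0\,\frac{(s/r)^{1/2}H(x)W_0+\delta}{W_0+\delta}. \tag{3.5}$$
Off $G$ we have $\Gamma\le1\le C_\kappa\lambda H$. Hence, on all of $B_R(z)$,
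$$\sup_{s\le6R}\Gamma(x,s)\le C_\kappa H(x)\Gamma_0. \tag{3.6}$$
If $H(x)>H_0\ge2^m$, then $S^R(x)>\frac12H_0(1+S(z,r))$. So Lemma 1(c) gives
$$R^{-k}\mu\big(B_R(z)\cap\{H>H_0\}\big)\le CH_0^{-2}\theta(z,6R)+C_\kappa\lambda^2. \tag{3.7}$$
Now rescale $B_R(z)$ to the unit ball $B$.

**Step 3: type (GL).** Take $\kappa=1/8$. If the claim fails, there is a sequence of examples with $\eta\to0$ and $\mathcal K\to\infty$. Put $b^2=4\Gamma_0^2/\kappa$, which tends to $0$. By (3.3) and (3.4), $\mu(B)\le b^2$, $\sigma(B)=o(b^2)$, and the rescaled $K$ tends to $0$.

Let $H_0=\Gamma_0^{-1/2}$. Eventually $\{H\le H_0\}\subset G$. On this set, summing (3.5) over scales gives $|u-u_B|\le C\Gamma_0^{1/2}$. By (3.7), the complement has energy $o(b^2)$. So (3.1) holds.

Lemma 3 and subharmonicity now give
$$\Gamma_0^2=\theta(z,r)\le(\kappa^2+o(1))\,b^2=(\tfrac12+o(1))\Gamma_0^2,$$
a contradiction.

**Step 4: type (H).** Let $\mathsf P$ be the projection onto $T_uN$. Then
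$$-A(\nabla u,\nabla u)=(\mathsf P\nabla\mathsf P-\nabla\mathsf P\,\mathsf P)\cdot\nabla u.$$
So, with Euclidean derivatives on $B$,
$$-\Delta u=\Omega\cdot\nabla u+f+\operatorname{div}Z.$$
Here $\Omega$ is antisymmetric and $|\Omega|\le C1_G|\nabla u|$. The other terms satisfy $|f|\le C(1_{B\setminus G}|\nabla u|^2+|\tau|)$ and $|Z|\le CK|\nabla u|$. By (3.4), (3.5) and (3.7),
$$\|\Omega\|_{\mathcal M}\le C\eta,\qquad\|f\|_{L^1}+\|Z\|_{L^2}\le C_\kappa\lambda.$$

Take $P,\Xi$ from (T1) and put $Y=P^{-1}\nabla u$. Let $\varphi\in C_c^\infty(B_{1/4})$ with $\|\nabla\varphi\|_{q'}\le1$. Since $q'>m$, we have $\|\varphi\|_\infty+\|\nabla\varphi\|_{\mathcal M}\le C$. Integrating by parts,
$$\int Y\cdot\nabla\varphi=-\int\Xi\cdot\nabla(\varphi P^{-1})\,(u-u_B)+O(C_\kappa\lambda),$$
$$\int(Y_i\partial_l\varphi-Y_l\partial_i\varphi)=-\int(\partial_iP^{-1}\partial_l\varphi-\partial_lP^{-1}\partial_i\varphi)(u-u_B).$$

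The integrals on the right are sums of terms $\int Jw$. Here $w$ is a component of $\chi(u-u_B)$, with $\chi$ a cutoff between $B_{1/4}$ and $B_{1/2}$. The function $J=\xi\cdot\nabla\psi$ is supported in $B_{1/4}$ and has mean zero, with $\operatorname{div}\xi=0$ and $\|\xi\|_{\mathcal M}\|\nabla\psi\|_{\mathcal M}\le C\eta$.

We estimate $J^*$ as in [CLMS]. For bumps $\phi$ supported in $B$, write $\int J\phi=-\int(\psi-c)\,\xi\cdot\nabla\phi$ and use the Sobolev–Poincaré inequality with exponent $t_m=2m/(m+1)$. For larger bumps, use $\int J=0$. This gives
$$J^*\le C1_BM_{t_m}(1_B\xi)\,M_{t_m}(1_B\nabla\psi)+C\eta(1+|x|)^{-m-1}.$$
By (T3), $\int_{B_s(x)}J^*\le C\eta s^k$ for every ball, and $\int J^*\le C\eta$.

By (3.6), $w^\#\le C_\kappa H\Gamma_0$ on $B$. Indeed, on a ball of radius $s$ the cutoff adds only $Cs|u_{B_s}-u_B|\le C_\kappa s\log(2/s)H\Gamma_0$. Outside $B$ we have $w^\#\le C\|w\|_1\le C_\kappa\Gamma_0$. So (T2) and Lemma 1(b) give $|\int Jw|\le C_\kappa\eta\Gamma_0$.

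Thus $\operatorname{div}Y$ and $\operatorname{curl}Y$ have $W^{-1,q}(B_{1/4})$ norms at most $C_\kappa(\eta\Gamma_0+\lambda)$. By the Calderón–Zygmund inequality, $Y$ differs on $B_{1/4}$ from a harmonic field by at most $C_\kappa(\eta\Gamma_0+\lambda)$ in $L^q$. Therefore
$$\Gamma_0\le C\kappa\,\Gamma(z,R)+C_\kappa(\eta\Gamma_0+\lambda)\le\big(2C\kappa^{1/2}+C_\kappa\eta+2C_\kappa/\mathcal K\big)\Gamma_0.$$
Choosing $\kappa$ small, and then $\eta$ small, bounds $\mathcal K$. ∎

**Lemma 5.** *Lemma 3 holds without hypothesis (3.1).*

*Proof.* Let $r=(1-R)/6$. On $B_R\cap\{S_j^r\le b_j\}$, Lemma 4 gives $|u_j-(u_j)_{B_1}|\le C_Rb_j^{1/2}$. By Lemma 1(c), the rest of $B_R$ has energy at most $C_R\sigma_j(B_1)=o(b_j^2)$. Since the maps are bounded, (3.1) follows. ∎

A *blow-up sequence* is a sequence of admissible maps on balls $B_{R_j}$ with $R_j\to\infty$, in normal coordinates, such that $K_j\to0$, $\mu_j$ is locally bounded, and $\sigma_j\to0$ locally. It is *flat* if $\mu_j\rightharpoonup\Theta\mathcal H^k\llcorner L_0$ for a linear $k$-plane $L_0$ and a constant $\Theta>0$.

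**Proposition 6.** *There is $\eta_0>0$ such that the following hold.*

(a) *Every flat blow-up sequence has $\varepsilon_j\to0$ and $\Theta\ge\eta_0$.*

(b) *Consider a sequence as in Theorem A, or a blow-up sequence with $\varepsilon_j\to0$. Suppose that $u_j\rightharpoonup u$, $\mu_j\rightharpoonup\mu=|\nabla u|^2dv+\nu$ and $\sigma_j\rightharpoonup\sigma$. Then $\nu=\Theta\mathcal H^k\llcorner\Sigma$ is rectifiable, with $\Theta\ge\eta_0$. For $\nu$-a.e. $z$, we have $S(z,0)<\infty$, and the rescalings of $\mu$ at $z$ converge to $\Theta(z)\mathcal H^k\llcorner T_z\Sigma$.*

*Proof.* (a) If $\varepsilon_j\ge c>0$ along a subsequence, then $\Delta u_j$ is bounded in $L^2_{loc}$, and the limit measure is absolutely continuous. So $\varepsilon_j\to0$.

Suppose there were flat limits with $\Theta_i\to0$. A diagonal sequence with $b_i^2=2\alpha_k\Theta_i$ would have a nonzero singular normalized limit. This contradicts Lemma 5.

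(b) By differentiation of measures, for $\nu$-a.e. $z$ and all small $r$,
$$\sigma(B_r(z))\le C_z\mu(B_r(z)),\qquad\nu(B_r(z))\ge c_z\mu(B_r(z))\ge c_z'r^m.$$
Inequality (2.3) passes to the limit, and $h(z,s)\le C_zs\,\theta(z,s)^{1/2}$. By Gronwall's lemma, $\theta(z,\cdot)$ is bounded. Hence $S(z,0)<\infty$, and $\theta(z,0^+)$ exists.

Suppose that $\theta(z,0^+)=0$. The lower bound $c_z'r^m$ provides radii $r_i\to0$ with $\mu(\overline{B_{r_i}})\le2^{m+1}\mu(B_{r_i/2})$. Put $b_i^2=2r_i^{-k}\mu(\overline{B_{r_i}})$, and rescale $B_{r_i}(z)$ to $B_1$.

Lemma 5 applies to every choice of sufficiently large indices $j=j(i)$. So, up to errors that tend to $0$ as $i\to\infty$, and for all large $j$:

- the field $b_i^{-1}\nabla u_j$ lies in a fixed compact set of harmonic fields in $L^2(B_{3/4})$;
- the normalized potential energy on $B_{3/4}$ vanishes.

Letting $j\to\infty$ gives $\nu(B_{1/2})=o(b_i^2)$ in the rescaled ball. This contradicts the choice of $z$ and $r_i$.

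So $\mu$ has positive finite $k$-density $\nu$-a.e. In particular $\nu$ is singular with respect to volume, and $\nu(B_r)/\mu(B_r)\to1$ at $\nu$-a.e. point. Now (T4) gives rectifiability and tangent planes. Part (a) and a diagonal argument give $\Theta\ge\eta_0$. ∎

We decrease $\eta_0$ so that every nonconstant harmonic sphere has energy at least $\eta_0$.

## 4. The transverse second moment is subharmonic

**Lemma 7.** *Consider a flat blow-up sequence and a ball $B_R$ centred on $L_0$. Let $L_j,L_j'$ be affine $k$-planes with*
$$\mathcal E_j=\int_{B_R}\big(\operatorname{dist}(\cdot,L_j)^2+\operatorname{dist}(\cdot,L_j')^2\big)\,d\mu_j\to0.$$
*Then both sequences of planes converge to $L_0$. Write them as graphs of affine maps $\ell_j,\ell_j'$ over $L_0$. For large $j$,*
$$\sup_{L_0\cap B_R}|\ell_j-\ell_j'|^2\le CR^{-k}\mathcal E_j.$$

*Proof.* Convergence of the planes follows from convergence of $\mu_j$. For large $j$ and $X=(x,y)$,
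$$|\ell_j(y)-\ell_j'(y)|\le2\operatorname{dist}(X,L_j)+2\operatorname{dist}(X,L_j').$$
On the finite-dimensional space of affine maps, the quadratic forms $\int_{B_R}|\ell(y)|^2d\mu_j$ converge to $\Theta\int_{L_0\cap B_R}|\ell|^2$. Finally, $\Theta\ge\eta_0$. ∎

The next proposition is the core of the paper. It says that if $\beta$ grows slowly towards large scales, then somewhere it grows like $1/s$ towards small scales $s$.

**Proposition 8.** *Consider a flat blow-up sequence with $b_j:=\beta_j(0,1)>0$. Assume that $\sigma_j(B_R)=o(b_j^2)$ for every $R$, and that*
$$\limsup_j\beta_j(0,2^l)/b_j\le C_02^{l/2}\qquad(l\ge1).$$
*Then there is a subharmonic function $U\ge0$ on $L_0$, with $U\not\equiv0$, such that along a subsequence*
$$\liminf_j\frac{\beta_j(z_j,s)^2}{b_j^2}\ge\frac{\alpha_kU(z)}{s^2}\qquad\text{whenever }z_j\to z\in L_0\text{ and }s>0. \tag{4.1}$$

*Proof.* We have $b_j\to0$. Also $K_j=o(b_j^2)$, because $K_j\mu_j\le\sigma_j$. After rigid motions tending to the identity, the optimal plane for $\beta_j(0,1)$ is $L_0=\{x=0\}$. Write $x$ in polar coordinates $(\rho,\vartheta)$.

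**Step 1: limits.** By Lemma 7, the optimal planes at scales $2^l$ and $2^{l+1}$ differ by at most $C2^{3l/2}b_j$ on $B_{2^l}$. Hence they differ by at most $C2^{l/2}Rb_j$ on $B_R$ for $R\ge2^l$. Summing over $l$ and passing to a subsequence,
$$b_j^{-2}|x|^2\mu_j\rightharpoonup\lambda,\qquad\lambda(B_R)\le CR^{m+1}\ \ (R\ge1),\qquad\lambda(\overline{B_1})\ge1.$$

By Lemma 2(b), $b_j^{-2}e_j^\parallel dX$ converges to a Radon measure $\gamma$. By Lemma 2(a), $(u_j-(u_j)_{B_1})/b_j\rightharpoonup v$ in $L^2_{loc}(\mathbb R^m)$, where
$$\int_{B_R}|v-v_{B_R}|^2\le CR^{m+1}\ \ (R\ge1),\qquad\nabla_yv\in L^2_{loc}(\mathbb R^m). \tag{4.2}$$
Away from $L_0$, Lemma 5 shows that $v$ is harmonic and that the gradients converge strongly. Hence
$$\lambda=|x|^2|\nabla v|^2dX+\lambda_0,$$
with $\lambda_0$ supported on $L_0$.

For $\phi\in C_c^\infty(\mathbb R^k)$ and $\Psi\in C_c^\infty(\mathbb R^2)$, insert $\xi=(\phi\nabla\Psi,-\Psi\nabla\phi)$ in (2.1). The mixed terms cancel. With $a,b$ indexing $x$, and $i,l$ indexing $y$, we get
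$$\int\phi\,\Psi_{ab}T_{ab}=\int\Psi\,\phi_{il}T_{il}+O\Big(\int|\tau_j||\nabla u_j||\xi|\Big)+o(b_j^2). \tag{4.3}$$
Note that $\phi_{il}T_{il}=e\,\Delta\phi+O(e^\parallel)$.

**Step 2: the first moment vanishes.** By Cauchy–Schwarz, $b_j^{-1}x\,\mu_j$ subconverges to a vector measure $f$ on $L_0$, with $|f|(B_R)\le CR^{k+3/2}$ for $R\ge1$.

In (4.3), take $\Psi$ equal to $x_a$ near $0$. The left side is $O(b_j^2)$ and the errors are $o(b_j)$. Dividing by $b_j$ shows that $f$ is harmonic. By its growth, $f$ is affine.

Optimality of the plane gives $\int_{B_1}x\cdot\ell(y)\,d\mu_j=0$ for every affine $\ell$. This passes to the limit, since Cauchy–Schwarz rules out concentration on $\partial B_1$. Taking $\ell=f$ gives $f=0$, that is,
$$b_j^{-1}x\,\mu_j\rightharpoonup0. \tag{4.4}$$

**Step 3: behaviour of $v$ at $L_0$.** Let $\bar v$ be the mean of $v$ in $\vartheta$, and put $w=v-\bar v$. Let $\psi_s(\rho)$ be a standard cutoff that vanishes for $\rho<s$ and equals $1$ for $\rho>2s$.

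The function $w$ is harmonic on all of $\mathbb R^m$. To see this, take a test function $\varphi$ and put $\varphi'=\varphi-\bar\varphi$, so that $|\varphi'|\le C\rho$. Then
$$\int w\Delta\varphi=\int w\,\Delta\big((1-\psi_s)\varphi'\big).$$
The last Laplacian is bounded in $L^2$ and supported in $\{\rho\le2s\}$. So the integral tends to $0$ as $s\to0$.

Put $a_\rho(y)=\rho\,\partial_\rho\bar v(\rho,y)$. Then $\partial_\rho a_\rho=-\rho\,\Delta_y\bar v$. The field $\nabla_y\bar v$ is harmonic off $L_0$ and lies in $L^2_{loc}(\mathbb R^m)$. By Caccioppoli's inequality, $\int_{\{s/C<\rho<Cs\}}|\Delta_y\bar v|^2=o(s^{-2})$, locally in $y$. Hence, for every fixed $C$,
$$\sup_{s/C\le\rho\le Cs}\|a_\rho-a_s\|_{L^2_{loc}(dy)}\to0\qquad(s\to0). \tag{4.5}$$

**Step 4: the second moment.** Choose a smooth compactly supported $\chi$ on $[0,\infty)$ with $\chi=1$ near $0$ and $\int\rho\chi\,d\rho=0$. Put $\chi_s=\chi(\cdot/s)$ and $\Psi_s(x)=\int_0^{|x|}\rho\chi_s(\rho)\,d\rho$. Then $\Psi_s$ has compact support, and
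$$(\Psi_s)_{ab}T_{ab}=e^\parallel\Delta\Psi_s-\rho\chi_s'\big(|\partial_\rho u|^2-\rho^{-2}|\partial_\vartheta u|^2\big).$$
Now $|\xi|\le C|x|$, so the tension error in (4.3) is $o(b_j^2)$.

Take $\phi\ge0$, divide (4.3) by $b_j^2$, and let $j\to\infty$. The smooth function $w$ is orthogonal to $\bar v$ on circles and contributes $O(s^2)$. We obtain
$$\int\phi\,\Delta\Psi_s\,d\gamma-2\pi\int\chi_s'(\rho)\int\phi|a_\rho|^2dy\,d\rho=\int\frac{\Psi_s}{\rho^2}\,\Delta\phi\,d\lambda+O(s^2).$$

Let $s\to0$. The first term tends to $2\int_{L_0}\phi\,d\gamma\ge0$. The right side tends to $\frac12\int\Delta\phi\,d\lambda_0$. Since $-\int\chi_s'=1$ and $\int|\chi_s'|\le C$, (4.5) gives
$$\frac12\int\Delta\phi\,d\lambda_0\ \ge\ \pi\limsup_{s\to0}\int\phi|a_s|^2dy\ \ge0. \tag{4.6}$$
So $\lambda_0=U\,dy$ for a subharmonic function $U\ge0$, which we take upper semicontinuous.

Suppose that $U\equiv0$. By (4.6), $a_s\to0$ in $L^2_{loc}$. Then $\bar v\in W^{1,1}_{loc}(\mathbb R^m)$, and testing with $\psi_s\varphi$ shows that $\bar v$ is harmonic across $L_0$. So $v$ is entire, and it is constant by (4.2). Then $\lambda=0$, contradicting $\lambda(\overline{B_1})\ge1$.

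**Step 5: proof of (4.1).** We may assume that $\beta_j(z_j,s)=O(b_j)$. Changing the centre of the normal coordinates costs $O(K_j)=o(b_j)$. By Lemma 7, the optimal plane is a graph $x=\ell_j(y)$ with $\ell_j=O(b_j)$.

For a cutoff $0\le\varphi\le1$ supported in $B_s(z)$, (4.4) gives
$$\int\varphi|x-\ell_j|^2d\mu_j\ge\int\varphi|x|^2d\mu_j-2\int\varphi\,\ell_j\cdot x\,d\mu_j=b_j^2\Big(\int\varphi\,d\lambda+o(1)\Big).$$
So the lower limit in (4.1) is at least $s^{-m}\lambda_0(B_s(z))\ge\alpha_ks^{-2}U(z)$. ∎

## 5. Summability of the $\beta$-numbers

Fix $0<p\le1$ and $0<\eta_*<\alpha_k\eta_0$. Put
$$\hat\beta(z,r)=\beta(z,r)\,1_{\{\theta(z,r)>\eta_*\}}.$$
Let $d_n(z,r)$ be the total variation of $\theta(z,\cdot)$ on $[2^{-n}r,2^nr]$.

**Lemma 9.** *For all $\Lambda,\delta>0$ there is an integer $n$ with the following property. Let $u$ be admissible on $B_{2^{n+1}r}(z)$, where $2^{n+1}r\le1$. Suppose that $\theta(z,s)\le\Lambda$ for $r\le s\le2^{n+1}r$. Then*
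$$\hat\beta(z,r)^p\le\delta\sum_{l=1}^n2^{-lp/2}\Big[\hat\beta(z,2^lr)^p+(lr)^{-k}\!\int_{B_{lr}(z)}\!\hat\beta(\cdot,2^{-l}r)^p\,d\mu\Big]+n\,\mathcal R(z,r),$$
*where*
$$\mathcal R(z,r)=\big(r^{2-k}\sigma(B_{2^{n+1}r}(z))\big)^{p/2}+d_n(z,r)+r^{-k}\!\int_{B_{2^nr}(z)}d_n(\cdot,r)\,d\mu.$$

*Proof.* Take counterexamples with $n=j\to\infty$, rescaled so that $z=0$ and $r=1$. Then $\theta_j(0,1)>\eta_*$, and $b_j=\beta_j(0,1)$ lies in $(0,\Lambda^{1/2}]$. Also $\mathcal R_j<b_j^p/j$. In particular $\sigma_j(B_R)=o(b_j^2)$ for every $R$, and we have a blow-up sequence.

Let $\mu_j\rightharpoonup\mu\ne0$ and $du_j\otimes du_j\rightharpoonup\mathcal Q\ge0$. For each $z'\in\{0\}\cup\operatorname{supp}\mu$ there are points $z_j'\to z'$ with $d_j(z'_j,1)\to0$. By (2.2), $s^{-k}\mu(B_s(z'))$ is constant in $s$, and $\mathcal Q\,(X-z')=0$. Subtracting the identity for the centre $0$ gives $\mathcal Qz'=0$.

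By (2.1), $\nabla\mu=2\operatorname{div}\mathcal Q$. So $\mu$ is invariant under translations in $L_0=\operatorname{span}(\operatorname{supp}\mu)$, and it is a multiple of Hausdorff measure on $L_0$. Since $s^{-k}\mu(B_s)$ is constant, $\dim L_0=k$. Thus the sequence is flat.

By Proposition 6(a), $\hat\beta_j(z_j,s)=\beta_j(z_j,s)$ for large $j$ whenever $z_j\to z\in L_0$ and $s$ is fixed. The failure of the inequality therefore gives $\beta_j(0,2^l)\le\delta^{-1/p}2^{l/2}b_j$ for large $j$. So Proposition 8 applies.

Divide the failed inequality by $b_j^p$. By (4.1) and Fatou's lemma for weakly converging measures,
$$1\ge\delta\,2^{lp/2}\,l^{-k}\,\Theta\int_{L_0\cap B_l}(\alpha_kU)^{p/2}\qquad\text{for every }l.$$
Since $U\not\equiv0$, this is false for large $l$. ∎

**Theorem 10.** *Let $u$ be admissible on $B_{10}(o)$, with $(\mu+\sigma)(B_{10}(o))\le\Lambda$. For $t\ge1$ put*
$$\zeta(z,r)=\big(2-d(z,o)-V(z,r)/t\big)_+,\qquad r_i=2^{-i}.$$
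*Then*
$$\sum_{i\ge0}\int\zeta(z,r_i)\,\hat\beta(z,r_i)^p\,d\mu(z)\le C(\Lambda,t,p,\eta_*).$$

*Proof.* Call the summands $I_i$. Let $\gamma_i$ be the restriction of $\mu$ to $Z_i=\{\zeta(\cdot,r_i)>0\}$.

For $z\in Z_i$ and $r_i\le s\le1$, we have $h(z,s)\le2ts^{1/2}$. By (2.4), also $\theta(z,s)\le\Lambda'=\Lambda'(\Lambda,t)$. Consequently $I_i\le C$, and $\gamma_i(B_s(x))\le Cs^k$ for all $x$ and all $s\ge r_i$. Lemma 1(b) then gives
$$\int(1+S(\cdot,r_i))\,d\gamma_i\le C. \tag{5.1}$$

Apply Lemma 9 with $\Lambda'$ and a constant $\delta$ to be chosen. For $i\ge n+3$, multiply its inequality at scale $r_i$ by $\zeta(z,r_i)$ and integrate. Below, $C$ is independent of $n$ and $\delta$.

*Larger scales.* Since $\zeta$ is nondecreasing in $r$, the term at scale $2^lr_i$ is at most $I_{i-l}$.

*Smaller scales.* Let $z\in Z_i$ and $z'\in B_{lr_i}(z)$. Then $\hat\beta(z',r_{i+l})\le C_n$ and $S(z',r_{i+l})\le C_nS(z,r_i)$. By Lemma 1(a),
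$$\zeta(z,r_i)\le\zeta(z',r_{i+l})+C_nr_i^{1/2}(1+S(z,r_i)).$$
By Fubini, the growth bound for $\gamma_i$, and (5.1), this term is at most $CI_{i+l}+C_nr_i^{1/2}$.

*Remainder.* On $Z_i$, the first part of $\mathcal R$ is at most $C_nr_i^{p/2}$. By Fubini, the other two parts, summed over $i$, contribute at most
$$C_n\int\sum_{i\in\mathcal I(z')}d_n(z',r_i)\,d\mu(z'),$$
where $\mathcal I(z')$ is the set of $i\ge n+3$ for which $B_{2^nr_i}(z')$ meets $Z_i$.

For such $i$, inclusion of balls gives $h(z',s)\le C_ns^{1/2}$ and $\theta(z',s)\le C_n$ on $[2^{-n}r_i,\frac12]$. By (2.2), the negative variation of $\theta(z',\cdot)$ on this interval is at most $C_n$, and hence so is the total variation. The intervals defining $d_n(z',r_i)$ overlap at most $2n+1$ times. So the inner sum is at most $C_n$.

We have shown that
$$I_i\le C\delta\sum_{l=1}^n2^{-lp/2}(I_{i-l}+I_{i+l})+\mathcal E_i,\qquad\sum_i\mathcal E_i\le C_n.$$
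Choose $\delta$ so that $C\delta\sum_{l\ge1}2^{-lp/2}\le\frac14$. This fixes $n$. Sum over $n+3\le i\le i_1$, and bound the $O(n)$ end terms using $I_i\le C$. This gives
$$\sum_{i\le i_1}I_i\le\frac12\sum_{i\le i_1}I_i+C_n.$$
Absorb the first term on the right and let $i_1\to\infty$. ∎

## 6. Proof of Theorem A

Pass to a subsequence with $\sigma_j\rightharpoonup\sigma$. The statements about $\nu$ are Proposition 6(b). Take $\eta_*=\alpha_k\eta_0/2$.

**Step 1: a good point.** At a fixed scale, $V_j\to V$ locally uniformly. The quantities $\theta$ and $\beta$ are lower semicontinuous under convergence of measures and centres. So Theorem 10 also holds for the limit pair $(\mu,\sigma)$.

Take $p=1$ and all integers $t\ge1$. By Proposition 6(b),
$$\sum_i\beta(x_0,2^{-i})<\infty\quad\text{for }\nu\text{-a.e. }x_0.$$
By Lemma 2(a), the means of $u$ on $B_r(x_0)$ converge as $r\to0$, and $x_0$ is a Lebesgue point.

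Fix such an $x_0$ that also satisfies Proposition 6(b). Rescale by radii $\rho_j\to0$ and take a diagonal subsequence. We obtain a flat blow-up sequence, again called $u_j$, with
$$\mu_j\rightharpoonup\Theta(x_0)\,\mathcal H^k\llcorner\{x=0\},\qquad u_j\to u(x_0)\ \text{ in }L^2_{loc}.$$
By Lemma 2(b), $e_j^\parallel\to0$ in $L^1_{loc}$. From now on we restrict the measures to $B_{10}$.

**Step 2: a good slice.** With $t=1$, put
$$G_j(y_0)=\sum_ir_i^{-k}\int_{\{|y-y_0|<r_i\}}\zeta_j(\cdot,r_i)\,\hat\beta_j(\cdot,r_i)^{1/4}\,d\mu_j.$$
Theorem 10 gives $\int G_j\,dy_0\le C$. By Chebyshev's inequality and the weak $(1,1)$ maximal inequality, we can choose $|y_j|\le\frac14$ with
$$G_j(y_j)\le C,\qquad\sup_{s>0}s^{-k}\int_{B_{10}\cap\{|y-y_j|<s\}}\big(e_j^\parallel dX+d\sigma_j\big)\to0. \tag{6.1}$$
We also require the slice $\{y=y_j\}$ to avoid the set $\{z:\limsup_{r\to0}\theta_j(z,r)>0\}$. This set is $\mathcal H^k$-null because $e_j\in L^1$.

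Translate so that $y_j=0$, and identify $x$ with $(x,0)$. For $|x|\le2$ we have $S_j(x,0)\le\delta_j$, where $\delta_j\to0$. By (2.3),
$$r\mapsto\theta_j(x,r)^{1/2}+C\delta_jr\quad\text{is nondecreasing and uniformly bounded on }(0,4]. \tag{6.2}$$
By Dini's theorem, for each fixed $j$, $\theta_j(x,r)\to0$ uniformly on $\{|x|\le2\}$ as $r\to0$.

**Step 3: frames.** A *frame* is either the root $(x_j,r_j)=(0,1)$ or a sequence with $x_j\to0$ and $r_j\to0$. Consider the maps $u_j(x_j+r_jx,r_jy)$. Their coordinates agree asymptotically with normal coordinates.

By (6.1), (6.2) and (2.1), a subsequence converges weakly to a map $\omega(x)$. The energy measures converge to $\bar\mu\times dy$, where $\bar\mu$ is a finite measure on $\mathbb R^2$. The rescaled densities converge locally uniformly to
$$\theta_\infty(x,R)=\alpha_k\int\big(1-|x'-x|^2/R^2\big)_+^{k/2}\,d\bar\mu(x'). \tag{6.3}$$
Call $\bar\mu(\mathbb R^2)$ the *mass* of the frame.

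If $\varepsilon_j/r_j\ge c>0$, then (6.1) and $|\nabla F|^2\le CF$ show that the Laplacians tend to $0$ in $L^2_{loc}$. The convergence is then strong, $\omega$ is a bounded harmonic function, and $\bar\mu=0$.

For a frame of positive mass, therefore, $\varepsilon_j/r_j\to0$. Proposition 6(b) gives
$$\bar\mu=|\nabla\omega|^2dx+\text{finitely many atoms, each of mass at least }\eta_0.$$
Off the atoms the convergence is strong, so $\omega$ is weakly harmonic there. For (GL), this follows by passing to the limit in $\Delta\Pi(u)=D^2\Pi(\nabla u,\nabla u)+D\Pi\,\tau$. Points have zero capacity, so $\omega$ is a harmonic sphere by (T5).

Apply Lemma 4 on small balls of fixed radius in the frame. It shows that the restrictions to the slice converge to $\omega$ locally uniformly off the atoms.

**Step 4: the tree.** Call a frame *essential* if $\omega$ is nonconstant or $\bar\mu$ has at least two atoms. Let $a$ be an atom, of mass $\mathfrak a$, of a frame $(x_j,r_j)$. We construct an essential frame $(x_j',r_j')$, called its *child*, such that:

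- $r_j'/r_j\to0$ and $(x_j'-x_j)/r_j\to a$;
- every subsequential limit of every frame $(x'_j,s_j)$ with $r_j'\ll s_j\ll r_j$ consists of a single atom at $0$.

Take a small closed disc about $a$ that contains no other atom, and the corresponding discs in the slice. Let $r_j'$ be the least radius at which the maximum of $\theta_j(\cdot,r)$ over this disc equals $\eta_*$. Let $x_j'$ be a maximum point. Step 2 gives $r_j'>0$, and (6.2) and (6.3) give the first property. The limit in this frame is nonzero and satisfies $\theta_\infty(\cdot,1)\le\eta_*$. So it has no atoms, and the frame is essential.

By (6.2) and (6.3), every intermediate frame has mass at most $\mathfrak a$. It also has an atom at $0$ whose mass is at least that of $(x_j',r_j')$. If its limit contains anything else, it is essential and its mass is larger by at least $\eta_0$. In that case, replace $(x_j',r_j')$ by it. After finitely many replacements the second property holds.

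The atoms of the child have mass at most $\mathfrak a-\eta_0$. So iteration from the root, whose limit is $\Theta(x_0)\delta_0$, produces a finite tree.

**Step 5: the necks.** Fix an atom and its child as above, and put $z_j=(x_j',0)$. Let $A_j\to\infty$ slowly. Let $\mathcal N_j$ be the set of dyadic radii in $[A_jr_j',\,r_j/A_j]$.

For any $s_j\in\mathcal N_j$, the rescalings at $(z_j,s_j)$ subconverge to a flat limit on $\{x=0\}$, of density at least $\eta_0$. The assertions below therefore hold uniformly for $s\in\mathcal N_j$, and for fixed dyadic multiples of such $s$.

First, $\beta_j(z_j,s)\to0$. Next, the points $z\in B_{s/4}(z_j)$ with $\theta_j(z,s)>\eta_*$ have $\mu_j$-measure at least $cs^k$. At such points $V_j(z,s)\le C\delta_j$, so $\zeta_j(z,s)\ge\frac12$. They also satisfy
$$\beta_j(z_j,s/2)\le C\hat\beta_j(z,s)+CK_js^2.$$
Thus (6.1) gives $\sum_{\mathcal N_j}\beta_j(z_j,s)^{1/4}\le C$. Since the terms tend to $0$ uniformly,
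$$\sum_{s\in\mathcal N_j}\beta_j(z_j,s)^{1/2}\to0. \tag{6.4}$$

*No energy is lost.* Define $\beta^0_j(s)$ like $\beta_j(z_j,s)$, but using only planes through $z_j$. It also tends to $0$ uniformly.

For a fixed dyadic $\kappa$, apply Lemma 7 on $B_{\kappa s}(z_j)$ to the optimal planes for $\beta_j(z_j,s)$ and $\beta^0_j(\kappa s)$. The first plane then passes within distance $s\,(C_\kappa\beta_j(z_j,s)+C\kappa\beta_j^0(\kappa s))$ of $z_j$. Translating it to pass through $z_j$ gives
$$\beta_j^0(s)\le C_\kappa\beta_j(z_j,s)+C\kappa\,\beta_j^0(\kappa s).$$
Choose $C\kappa\le\frac12$ and sum over $s$. By (6.4), $\sum_{\mathcal N_j}\beta_j^0(s)\to0$.

For a plane through the centre, $|X\cdot\nabla u|^2\le2|x|^2|\nabla u|^2+2|y|^2|\nabla_yu|^2$. So (2.2) and Lemma 2(b) give
$$|\theta_j(z_j,s)-\theta_j(z_j,s/2)|\le C\beta_j^0(2s)^2+C\delta_js.$$
The sum over $\mathcal N_j$ tends to $0$. If $A_j$ grows slowly enough, then by (6.3) the densities at the two ends tend to $\alpha_k\mathfrak a$ and to $\alpha_k$ times the mass of the child. Hence
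$$\mathfrak a=\text{mass of the child}. \tag{6.5}$$

*No length is lost.* Let $s/2\le|x-x_j'|\le s$. For large $j$, the ball $B_{s/8}(x)$ lies in $B_{2s}(z_j)$, at distance at least $s/4$ from the optimal plane. So $\theta_j(x,s/8)\le C\beta_j(z_j,2s)^2$. Lemmas 4 and 2(a) give
$$|u_j(x,0)-(u_j)_{B_{2s}(z_j)}|\le C\big(\beta_j(z_j,16s)+\delta_js\big)^{1/2}.$$
Consecutive closed annuli meet. So by (6.4), the oscillation of $u_j(\cdot,0)$ on the whole neck tends to $0$.

Let $A_j$ grow so slowly that the uniform convergence from Step 3 extends to the ends of all necks. Then
$$\omega_{\rm child}(\infty)=\omega_{\rm parent}(a). \tag{6.6}$$

**Step 6: conclusion.** Let $\omega_1,\dots,\omega_J$ be the nonconstant maps in the tree. Summing (6.5) over the tree gives statement 1 and the bound on $J$.

The root map is the constant $u(x_0)$, and every leaf is nonconstant. So (6.6) gives statement 2.

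The unit disc of the slice is covered by the necks and the regions of uniform convergence. On the region belonging to a given frame, consider the sum in statement 3. The terms of its ancestors telescope by (6.6). All other terms, except its own, are $o(1)$. The same telescoping applies on the necks. This proves the uniform convergence in statement 3. The separation of scales holds by construction, and the assertion about Lebesgue points comes from Lemma 4. ∎

## 7. Proofs of the remaining statements

*Proof of Corollary B.* For $\phi\in C^\infty(M)$,
$$\frac d{dt}\int\phi^2e_j=-2\int\phi^2|\partial_tu_j|^2-4\int\phi\,\partial_tu_j\cdot\nabla_{\nabla\phi}u_j\le2\int|\nabla\phi|^2e_j.$$
Taking $\phi=1$ bounds $\iint|\tau_j|^2$, so the maps $t\mapsto u_j(t)\in L^2$ are equicontinuous. Helly's theorem, applied to a countable dense set of $\phi$, gives a subsequence whose energy measures converge for every $t$.

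By Fatou's lemma, $\liminf_j\int|\tau_j(t)|^2<\infty$ for a.e. $t$. Apply Theorem A to a further subsequence, which may depend on $t$. ∎

*Proof of Theorem C.* Since $\tau=0$, we have $\sigma=K\mu$. Then (2.3) and Gronwall's lemma bound $\theta$, and hence $V$, on $B_2(o)$. Apply Theorem 10 with $t$ large, $p=2/l$ and $\eta_*<\min\{16^{-k}\eta_B,\alpha_k\eta_0\}$. This gives
$$\sum_i\int_{B_1(o)}\hat\beta(\cdot,r_i)^p\,d\mu\le C.$$

For a regular point $x\in B_{1/2}(o)$, let $r\le2^{-6}$ be the largest dyadic radius with $\theta(x,r)\le\eta_B$. By (T6), on $B_{r/2}(x)$ each map $u-c$ solves a linear elliptic system whose coefficients satisfy scale-invariant smooth bounds. Hence
$$r^l|\nabla^lu(x)|\le C\inf_c\Big(r^{-m}\int_{B_r(x)}|u-c|^2\Big)^{1/2}.$$
If $r=2^{-6}$, this bounds $|\nabla^lu(x)|$.

Otherwise $\mu(B_{2r}(x))>\eta_B(2r)^k$. Every $z\in B_{2r}(x)$ then has $\theta(z,32r)>\eta_*$. Lemma 2(a) on $B_{4r}(z)$ gives $r^l|\nabla^lu(x)|\le C\hat\beta(z,32r)$. Average over $z$ and use $lp=2$:
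$$|\nabla^lu(x)|^{p}\le C+C\sum_{i\ge7}r_i^{-m}\int_{B_{2r_i}(x)}\hat\beta(z,32r_i)^p\,d\mu(z).$$
Integrate in $x$, apply Fubini, and cover $M'$ by finitely many such balls. ∎

*Proof of Proposition D.* Let $\omega$ be a nonconstant harmonic sphere. The maps $u(x,y)=\omega(x/\lambda)$ have locally bounded energy, and $\int_{B_1}|\nabla^lu|^q\ge c\lambda^{2-lq}$. Letting $\lambda\to0$ proves the first claim.

For the second, let $p_0=\omega(\infty)$. Take a round $k$-sphere of radius $r$ in $\mathbb R^{m-1}\times\{0\}$, with normal coordinates $x=(|X'|-r,X_m)$. Let $\chi$ be a cutoff supported in $\{|x|<\frac12\}$ and equal to $1$ near $0$. Put
$$u=\Pi\big(p_0+\chi(x/r)(\omega(x/\lambda)-p_0)\big).$$
As $\lambda\to0$, the energy measure tends to $E(\omega)$ times the area measure of the sphere. Moreover $|\tau|\le C_r(|\nabla u|+\lambda)$, so $\tau\to0$ in $L^q$ for every $q<2$.

Place about $r^{-k}$ disjoint copies evenly in a unit cube. This is possible because their spacing $r^{k/m}$ is much larger than $r$. Let $r\to0$, with $\lambda\to0$ sufficiently fast. The resulting smooth maps have bounded energy, and their tension tends to $0$ in $L^q$. Their defect measure is a positive multiple of Lebesgue measure on the cube, which is not $k$-rectifiable. ∎
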